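\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,a4wide,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\rmax}{\widetilde{\max}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{hyp}[defn]{Hypothesis}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\title{A variational principle for the eigenvalues of non-self-adjoint
Berezin--Toeplitz operators on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

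\begin{document}
\maketitle

\begin{abstract}
We determine the limit distribution of the eigenvalues of Berezin--Toeplitz
operators on the two-torus with random real-analytic symbols, with no
smallness assumption on the skew-adjoint part. Its logarithmic potential is the
infimum of the upper bounds which Melin and Sj\"ostrand attach to complex
deformations of phase space. The limit depends on the domain of holomorphy of
the symbol. It can have a positive density on an open set, so that
Bohr-Sommerfeld rules do not hold in general.

The optimal deformations are built from special Lagrangian tori, which we
construct as pseudoholomorphic curves and quantize by a complex Egorov theorem
valid in smooth regularity.
\end{abstract}

\section{Introduction}

The eigenvalues of the quantization of a real observable $f$ are distributed,
in the semiclassical limit, like the values of $f$. For complex-valued analytic
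$f$ this Weyl law usually fails. Indeed, the spectrum does not depend on the
Hilbert norm, whereas a change of norm amounts to moving the phase space inside
its complexification, which changes the values of $f$. Non-self-adjoint
Bohr-Sommerfeld rules are proved by finding a deformation adapted to the
operator, generally by perturbation from a self-adjoint or integrable model.

Melin and Sj\"ostrand \cite{MS1} proposed to select the deformation by a
variational problem. Each deformation $\Lambda$ bounds the logarithm of the
determinant from above by the integral of $\log|f|$ over $\Lambda$. They
studied the critical points of this integral and left its minimisation open. The
purpose of this article is to carry out their programme on the two-torus: we
construct minimising sequences, and we prove that the infimum is the true growth
rate of the determinant for generic analytic symbols.

\subsection{The quantized torus and its complex deformations}

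Let $M=\R^2/2\pi\Z^2$, with its square complex structure, and let $L\to M$ be a
prequantum line bundle of degree one and constant curvature. The space
$H^0(M,L^{\otimes k})$ has dimension $k$. Given $f:M\to\C$, let
$T_k(f)=\Pi_kf\Pi_k$, where $\Pi_k$ is the Bergman projector, and let
\[
F_k(f)=\frac1k\log|\det T_k(f)|,\qquad
\mu_k(f)=\frac1k\sum_{\lambda\in{\rm sp}(T_k(f))}\delta_\lambda
=\frac1{2\pi}\Delta_\lambda F_k(f-\lambda),
\]
eigenvalues being counted with algebraic multiplicity.

The complexification of $M$ is $X=\C^2/2\pi\Z^2$, with coordinates $z=x+iy$. We
set
\[
e_m(z)=e^{im\cdot z}\quad(m\in\Z^2),\qquad
\sigma=\dd z_1\wedge\dd z_2,\qquad
\vartheta=y_1\dd x_2-y_2\dd x_1,
\]
so that $\dd\vartheta=\Im\sigma$.

\begin{defn}
An \emph{exact IR-torus} is a smooth embedded torus $\Lambda\subset X$ whose
inclusion is a homotopy equivalence, on which $\vartheta$ is exact and $\sigma$
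vanishes nowhere. It is \emph{admissible} if it is joined to $M$ by a smooth path
of exact IR-tori in $X$.
\end{defn}

On such a torus, $\sigma$ is a real area form of total mass $4\pi^2$. We write
$\av{\phi}{\Lambda}=(4\pi^2)^{-1}\int_\Lambda\phi\,\sigma$. A \emph{tube} is a
set $\Omega=M+iB$ with $B\subset\R^2$ open, convex and containing $0$. Every
real-analytic function on $M$ belongs, for some tube, to the Fr\'echet space
$\Hol(\Omega)$ of holomorphic functions. For $f\in\Hol(\Omega)$ we define
\begin{equation}\label{eq:I}
I_\Omega(f)=\inf\left\{\av{\log|f|}{\Lambda};\ \Lambda\subset\Omega
\text{ admissible}\right\}\in[-\infty,+\infty).
\end{equation}

\subsection{Eigenvalues beyond the perturbative regime}

In one degree of freedom, Bohr-Sommerfeld rules hold near regular energies for
small analytic perturbations of self-adjoint operators. This is due to Rouby
\cite{Rou} for pseudodifferential operators and to Deleporte and Le Floch
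\cite{DLF} for Berezin--Toeplitz operators; see \cite{Hit,Reg} for elliptic
critical values, and \cite{MS2} for two degrees of freedom. Far from the
self-adjoint case, the symbols $\cos x_1+c\cos x_2$ with $c\notin\R$, which
include the Scottish flag of \cite{TC}, were recently treated by exact
identities \cite{BO} and by the complex WKB method \cite{KO}. In these
one-dimensional results the eigenvalues accumulate on curves. On the other hand,
the Weyl law is restored by adding a polynomially small random matrix
\cite{HS,CZ,Vog,Olt}, a perturbation which destroys analyticity.

Our first result says that \eqref{eq:I} is the best upper bound for the
determinant which is stable under analytic perturbations.

\begin{theorem}\label{thm:1}
Let $\Omega$ be a tube and let $f\in\Hol(\Omega)$.
\begin{enumerate}
\item If $f_k\to f$ in $\Hol(\Omega)$, then
$\limsup F_k(f_k)\leq I_\Omega(f)$.
\item There exist trigonometric polynomials $f_k$ such that $f_k\to f$ in
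$\Hol(\Omega)$ and $F_k(f_k)\to I_\Omega(f)$.
\end{enumerate}
Moreover, $\lambda\mapsto I_\Omega(f-\lambda)$ is subharmonic, and
\[
\mu_\Omega(f):=\frac1{2\pi}\Delta_\lambda I_\Omega(f-\lambda)
\]
is a probability measure supported in $f(M)$.
\end{theorem}

The first item is the counterpart on the torus of the bound in \cite{MS1}; the
main point is the second one. One cannot always take $f_k=f$. For instance, for a
suitable $L$, the operator $T_k(e^{ix_1}-e^{ix_2})$ is nilpotent when $k$ is odd,
and its spectrum is close to the unit circle when $k$ is even. However, no
perturbation is needed if the symbol is drawn at random, once and for all,
among those with a given domain of holomorphy.

\begin{theorem}\label{thm:2}
Let $\Omega=M+iB$ be a tube with $B$ bounded, and let
$h_B(m)=\log\sup_\Omega|e_m|$. Let $f_0\in\Hol(\Omega)$, let $s_m>0$ satisfy
$\log s_m=-h_B(m)+o(|m|)$, and let
\[
f=f_0+\sum_{m\in\Z^2}s_m\xi_me_m,
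\]
where the $\xi_m$ are independent standard complex Gaussian variables. Then
$f\in\Hol(\Omega)$ almost surely, and as $k\to+\infty$,
\[
\E\,|F_k(f-\lambda)-I_\Omega(f-\lambda)|\to0\qquad\text{for every }\lambda\in\C.
\]
Moreover $\mu_k(f)\to\mu_\Omega(f)$ weakly, in probability.
\end{theorem}

Where the rules of \cite{DLF} apply, the limit is carried by curves. This is not
so in general, and the other extreme, a Weyl law on a shifted torus, also occurs.

\begin{theorem}\label{thm:3}
Let $f_0$ be a trigonometric polynomial and $\lambda_0\in\C$. Suppose that
$f_0-\lambda_0$ has exactly two zeros on $M$, both non-degenerate, and that no
coordinate of their difference lies in $\pi\Z$. There exist
$\epsilon\in\{\pm1\}^2$, $c>0$ and a neighbourhood $\mathcal E$ of $\lambda_0$
with the following property. If $0<R<c$, if $\Omega=M+i(-R,R)^2$, and if
$f\in\Hol(\Omega)\cap C^1(\overline\Omega)$ satisfies
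$\|f-f_0\|_{C^1(\overline\Omega)}<c$, then on $\mathcal E$ the measure
$\mu_\Omega(f)$ is the image of $\dd x/4\pi^2$ under $x\mapsto f(x+iR\epsilon)$.
In particular, it has a positive continuous density on $\mathcal E$.
\end{theorem}

One can take $f_0=e^{ix_1}+e^{ix_2}$ and $\lambda_0=1$. With
$s_m=\delta(1+|m|)^{-4}e^{-h_B(m)}$, the symbol of Theorem \ref{thm:2} satisfies
the hypothesis with probability tending to $1$ as $\delta\to0$. Its eigenvalues
then fill an open set. Thus the smallness hypothesis of \cite{DLF} cannot be
removed, even after discarding a null set of symbols.

Our results concern the macroscopic distribution, not individual eigenvalues.
We do not know whether the convergence in Theorem \ref{thm:2} is almost sure,
and we do not treat other surfaces.

\subsection{Special Lagrangian tori as optimal deformations}

We replace $\log|f|$ by a smooth, strictly plurisubharmonic function $\Psi$. The
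critical points of $\Lambda\mapsto\av\Psi\Lambda$ are then the tori on which
$\dd\dd^c\Psi$ vanishes, that is, special Lagrangian tori \cite{HL}. This
computation and the accompanying convexity are close to \cite{MS1}, and to
Donaldson's moment map picture \cite{Don}. In complex dimension two, special
Lagrangians are pseudoholomorphic curves, a fact used for instance in \cite{CJL}.
In Section \ref{sec:slag} we deduce from Gromov's compactness theorem that there
is exactly one critical torus. It need not be analytic, close to $M$, or a graph
over $M$. Section \ref{sec:quant} quantizes such tori.

Determinants can be computed on tori where the symbol does not vanish. In Section
\ref{sec:curve} we show that the critical torus avoids a slight perturbation of
the energy curve $\{f=0\}$, provided $f$ is a trigonometric polynomial and no cycle
of this curve has real action. This torus may leave $\Omega$. In Section
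\ref{sec:global} we confine it by adding to $f$ a few high frequencies which are
small inside $\Omega$, and we prove Theorems \ref{thm:1} and \ref{thm:2}. Theorem
\ref{thm:3} is proved in Section \ref{sec:example}.

We use the conventions $\dd^c=i(\overline\partial-\partial)$ and
$\{p,q\}=\partial_1p\,\partial_2q-\partial_2p\,\partial_1q$. We denote by $\rmax$
a regularised maximum: it is smooth, convex, non-decreasing in each variable,
commutes with the addition of constants, is at least $\max$, and equals $\max$
when its arguments differ by at least $1$.

\section{Quantization of admissible tori}\label{sec:quant}

Let $\hbar=2\pi/k$. We recall the Weyl calculus on the torus, see \cite{BdB}.
After exchanging $x_1$ and $x_2$ if necessary, one has
\begin{equation}\label{eq:weyl}
T_k(e_m)=e^{-\hbar|m|^2/4}W(m),\qquad
W(m)W(n)=e^{-i\hbar(m_1n_2-m_2n_1)/2}W(m+n),
\end{equation}
where $W(m)$ is unitary, and traceless unless $m\in k\Z^2$. For
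$p\in C^\infty(M)$ let $\Op(p)=\sum\widehat p(m)W(m)$. By \eqref{eq:weyl},
\begin{equation}\label{eq:moyal}
\Op(p)\Op(q)=\Op\left(pq+\tfrac{i\hbar}2\{p,q\}+\hbar^2\mathcal B(p,q)\right)
+O(\hbar^3)
\end{equation}
with $\mathcal B$ symmetric. Moreover $\Op(p)^*=\Op(\overline p)$,
$\limsup\|\Op(p)\|\leq\sup|p|$, and $k^{-1}{\rm tr}\,\Op(p)\to\av pM$.

\subsection{A complex Egorov theorem}

\begin{lem}\label{lem:param}
Every exact IR-torus satisfies $\av y\Lambda=0$. A smooth family $\Lambda_t$ of
admissible tori, indexed by an interval or a disc, has smooth parametrisations
$u_t:M\to\Lambda_t$ such that $u_t^*\sigma=\dd x_1\wedge\dd x_2$ and such that each
real partial derivative of $u_t$ in $t$ is of the form $\{q_t,u_t\}$, with $q_t$
smooth and complex-valued. The real parts of the $q_t$ can be prescribed at a given
value of $t$. If $\Lambda_0=M$, one can take $u_0={\rm id}$.
\end{lem}

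\begin{proof}
One has $\int_\Lambda y_j\sigma=\int_\Lambda y_j\dd x_1\wedge\dd x_2
=\int_\Lambda\dd x_j\wedge\vartheta=0$. Moser's argument gives area-preserving
parametrisations homotopic to the identity. After composing with translations of
$M$, the periodic map $u_t-{\rm id}$ has zero mean. The complex Jacobian matrix of
$u_t$ has determinant $1$, so that $\partial_tu_t=\dd u_t(Y)$ for a complex,
divergence-free vector field $Y$. The mean of $Y$ equals that of
$\partial_tu_t$, hence $Y$ is Hamiltonian. Composing $u_t$ with Hamiltonian flows
of $M$ adds arbitrary real functions to the $q_t$.
\end{proof}

\begin{prop}\label{prop:egorov}
Let $(u_t)_{0\leq t\leq1}$ be as in Lemma \ref{lem:param}, with $u_0={\rm id}$.
There exist invertible operators $S_k$ such that, for every fixed $m\in\Z^2$,
\[
S_kW(m)S_k^{-1}=\Op(e_m\circ u_1)+O(\hbar).
\]
\end{prop}

The propagator of $\Op(q_t)$ cannot be used for $S_k$, since it amplifies errors
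exponentially. We stabilise it by a feedback term.

\begin{proof}
For $G\in C^\infty(M\times M)$ and an operator $Z$, let
$G\cdot Z=\sum\widehat G(m,n)W(m)ZW(n)$. By \eqref{eq:weyl},
\[
\|G\cdot Z\|\leq C\|Z\|,\qquad G\cdot(G'\cdot Z)=(GG')\cdot Z+O(\hbar\|Z\|).
\]
Setting $p^\flat(x,x')=p(x)-p(x')$, one has $[\Op(p),Z]=p^\flat\cdot Z$.

Let $a_j=e^{iu_t^j}$ for $j=1,2$. There are smooth functions $G_1,G_2$ of
$(t,x,x')$ such that
\begin{equation}\label{eq:hefer}
q_t^\flat=G_1a_1^\flat+G_2a_2^\flat.
\end{equation}
Indeed, off the diagonal $a_1^\flat$ and $a_2^\flat$ have no common zero, because
$u_t$ is injective. Near the diagonal, $(a_1^\flat,a_2^\flat)$ is the product of
$x-x'$ by a smooth invertible matrix. One concludes by Taylor's formula and a
partition of unity.

Let $W_1=W(1,0)$, $W_2=W(0,1)$ and $A_j=\Op(a_j)$. We solve the nonlinear
differential equation
\[
i\hbar\,\partial_tS=\bigl(\Op(q_t)+G_1\cdot D_1+G_2\cdot D_2\bigr)S,\qquad
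D_j=SW_jS^{-1}-A_j,\qquad S(0)=1.
\]
Let $\delta=\|D_1\|+\|D_2\|$ and $\mathcal R=\hbar\delta+\delta^2+\hbar^3$. The
relation $e^{i\hbar/2}W_1W_2=e^{-i\hbar/2}W_2W_1$ is preserved by conjugation.
Since $\{a_1,a_2\}=-a_1a_2$, by \eqref{eq:moyal} the pair $(A_1,A_2)$ satisfies it
up to $O(\hbar^3)$. Subtracting, we find
\[
a_1^\flat\cdot D_2=a_2^\flat\cdot D_1+O(\mathcal R).
\]
Also $i\hbar\partial_tA_j=[\Op(q_t),A_j]+O(\hbar^3)$. Therefore
\begin{align*}
i\hbar\,\partial_tD_j&=q_t^\flat\cdot D_j-\sum_la_j^\flat\cdot(G_l\cdot D_l)
+O(\mathcal R)\\
&=\Bigl(q_t^\flat-\sum_lG_la_l^\flat\Bigr)\cdot D_j+O(\mathcal R)=O(\mathcal R)
\end{align*}
by \eqref{eq:hefer}. As long as $\delta\leq\hbar$, Gr\"onwall's lemma gives
$\delta\leq C\hbar^2$, and $S^{\pm1}$ cannot blow up. For large $k$ the solution
thus exists on $[0,1]$. We set $S_k=S(1)$; the claim follows by taking products
and inverses.
\end{proof}

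\subsection{Determinants}

\begin{prop}\label{prop:upper}
Let $\Lambda$ be an admissible torus in a tube $\Omega$, and let $f_k\to f$ in
$\Hol(\Omega)$. Then $\limsup F_k(f_k)\leq\av{\log|f|}\Lambda$. If $f$ has no zero
on $\Lambda$, then $F_k(f_k)\to\av{\log|f|}\Lambda$.
\end{prop}

\begin{proof}
Let $u=u_1$ parametrise $\Lambda$, let $S_k$ be as in Proposition
\ref{prop:egorov}, and let $h(m)=\max_\Lambda(-m\cdot y)$. By the Cauchy estimates,
$|\widehat{f_k}(m)|\leq Ce^{-h(m)-2\eta|m|}$ for some $\eta>0$.

Fix $R$ large. Any $m\neq0$ is a sum of $n=\lceil|m|/R\rceil$ integer vectors
$m^{(i)}$ with $|m^{(i)}-m/n|\leq2$. These belong to a finite set depending only
on $R$, so that $\|S_kW(m^{(i)})S_k^{-1}\|\leq2e^{h(m^{(i)})}$ for $k\geq k_0(R)$.
Since $h$ is homogeneous and Lipschitz, we obtain, uniformly in $m$ and
$k\geq k_0$,
\[
\|S_kW(m)S_k^{-1}\|\leq e^{h(m)+Cn}\leq C'e^{h(m)+\eta|m|}.
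\]
By dominated convergence, $A_k:=S_kT_k(f_k)S_k^{-1}=\Op(f\circ u)+o(1)$. By
polynomial approximation, $k^{-1}{\rm tr}\,\phi(A_k^*A_k)\to\av{\phi(|f|^2)}\Lambda$
for continuous $\phi$. We take $\phi(s)=\frac12\log(s+\tau)$ and let $\tau\to0$. If
$f\circ u$ has no zero, then $A_k^{-1}$ is bounded by \eqref{eq:moyal}, and one can
take $\tau=0$.
\end{proof}

This proves the first item of Theorem \ref{thm:1}.

\section{Special Lagrangian tori}\label{sec:slag}

Let $\mathcal P$ be the convex set of smooth functions $\Psi:X\to\R$ whose Levi
matrix $H=(\Psi_{j\bar l})$ is bounded above and below by positive constants. We
set
\[
\kappa=\sqrt{\det H},\qquad g=H/\kappa.
\]
At each point there are linear coordinates $\zeta$ in which $g$ is the standard
metric and $\sigma=\dd\zeta_1\wedge\dd\zeta_2$. Thus
$(\Re\sigma,\Im\sigma,\dd\dd^c\Psi/4\kappa)$ is pointwise a standard hyperk\"ahler
triple. Let $J$ be the almost complex structure defined by
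$\Re\sigma=g(J\cdot,\cdot)$. We call a surface \emph{special} if $\Im\sigma$ and
$\dd\dd^c\Psi$ vanish on it. Equivalently, it is $J$-holomorphic, and then $\sigma$
restricts to its $g$-area form. Unless otherwise stated, areas are measured with
$\sigma$.

We will use the following facts about almost complex $4$-manifolds.
\begin{itemize}
\item Two distinct, closed, connected, embedded $J$-curves which meet have
positive intersection number. A somewhere injective $J$-holomorphic map from a
torus, of class $A$, is an embedding if and only if $A\cdot A=c_1(A)$
\cite[Theorems 2.6.3 and 2.6.4]{McS}.
\item If $J_n\to J$ smoothly, a sequence of closed $J_n$-curves of fixed genus and
bounded area, in a compact set, has a subsequence converging to a stable map. The
convergence is smooth if the limit has no node \cite{Gro,Ye}.
\end{itemize}
We also need the usual monotonicity lemma.

\begin{lem}\label{lem:mono}
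Suppose that in a coordinate ball of radius $r$, the metric $g/s$ is equivalent to
the Euclidean one with constant $C$, for some $s>0$. A special surface which is
closed in the ball and contains its centre has area at least $c(C)sr^2$.
\end{lem}

\begin{proof}
Let $A(t)$ be the area inside the ball of radius $t$, and $l(t)$ the Euclidean
length of the boundary. Filling the boundary curves by cones and using
$\dd\sigma=0$, we get $A\leq C'sl^2$. The coarea formula gives $sl\leq C'A'$ almost
everywhere. It remains to integrate.
\end{proof}

\subsection{Existence and confinement}

\begin{prop}\label{prop:exist}
For every $\Psi\in\mathcal P$ there is a unique special exact IR-torus
$\Lambda_\Psi$. It is admissible, and it varies smoothly in smooth families of
$\Psi$.
\end{prop}

\begin{proof}
Let $\Psi_s=(1-s)|y|^2+s\Psi$, and let $\mathcal M$ be the set of pairs
$(s,\Lambda)$, with $s\in[0,1]$ and $\Lambda$ an exact IR-torus which is special for
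$\Psi_s$. For $s=0$, the function $y_1-iy_2$ is $J$-holomorphic, hence constant on
$\Lambda$. By Lemma \ref{lem:param}, $\Lambda=M$. It suffices to show that
$\mathcal M\to[0,1]$ is a proper local diffeomorphism.

The local statement is McLean's argument \cite{McL}. In a Weinstein neighbourhood
of $\Lambda$ for $\Im\sigma$, nearby exact IR-tori are graphs of $\dd\phi$, with
$\phi\in C^\infty(\Lambda,\R)$. The restriction of $\dd\dd^c\Psi_s$ to such a graph
is a $2$-form of zero integral. In the coordinates $\zeta$ one sees that its
linearisation is $\phi\mapsto\pm4\,\dd(\kappa*\dd\phi)$. This is an isomorphism
from $C^{2,1/2}/\R$ onto the $C^{0,1/2}$ forms of zero integral. The implicit
function theorem and elliptic regularity apply, with arbitrary parameters.

Let now $(s_n,\Lambda_n)\in\mathcal M$. The tori have area $4\pi^2$, hence bounded
diameter by Lemma \ref{lem:mono}. Since $\av y{\Lambda_n}=0$, they stay in a compact
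set, and a subsequence converges to a non-constant stable map of genus one. As
$\pi_2(X)=0$ and $\Re\sigma$ is closed, this map is constant on rational components.
The domain therefore has a smooth component of genus one, and by stability it has
no other. So the convergence is smooth. The limit is somewhere injective because
its class generates $H_2(X,\Z)$. This class satisfies $A\cdot A=c_1(A)$, since the
$\Lambda_n$ are embedded; hence the limit is embedded, and belongs to $\mathcal M$.
\end{proof}

\begin{lem}\label{lem:confine}
Let $P$ be a compact convex neighbourhood of $0$ in $\R^2$. If $\dd\dd^c\Psi$
restricts to zero on $M+iy$ for every $y\in\partial P$, then
$\Lambda_\Psi\subset M+i\,{\rm int}(P)$.
\end{lem}

\begin{proof}
For $y\in\partial P$, the torus $M+iy$ is special for every $\Psi_s$. It differs
from $\Lambda_{\Psi_s}$ by Lemma \ref{lem:param}, and their intersection number is
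zero, so they are disjoint. We conclude by continuity in $s$.
\end{proof}

\subsection{The critical value}

\begin{prop}\label{prop:V}
The functional $V(\Psi)=\av\Psi{\Lambda_\Psi}$ has the following properties.
\begin{enumerate}
\item Along smooth paths, $\partial_sV(\Psi_s)=\av{\partial_s\Psi_s}{\Lambda_{\Psi_s}}$.
Hence $V$ is non-decreasing and $|V(\Psi)-V(\Psi')|\leq\sup|\Psi-\Psi'|$.
\item If $\Psi$ depends only on $y$, then $V(\Psi)=\Psi(0)$.
\item If $\Psi(t,z)$ is smooth and plurisubharmonic in $(t,z)$, with
$\Psi(t,\cdot)\in\mathcal P$, then $V(\Psi(t,\cdot))$ is plurisubharmonic in $t$.
\item For $\Psi,\Psi'\in\mathcal P$ one has $V(\Psi)\leq\av\Psi{\Lambda_{\Psi'}}$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the parametrisations of Lemma \ref{lem:param}, we sum over repeated indices,
and brackets denote means over $M$. Since $u^*\partial\Psi$ is closed, for every
complex function $q$,
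\begin{equation}\label{eq:crit}
\langle\Psi_j(u)\{q,u^j\}\rangle=\frac1{4\pi^2}\int_M\dd q\wedge u^*\partial\Psi=0.
\end{equation}
This proves 1. In the case of item 2, $\Lambda_\Psi=M$.

For item 3, let $t$ be one complex variable. By choosing real parts in Lemma
\ref{lem:param}, we arrange that at a given $t$ one has $\partial_{\bar t}u=0$ and
$\partial_tu=v=\{q,u\}$. By item 1, at this point
$\partial_{\bar t}\partial_tV=\langle\Psi_{t\bar t}+\Psi_{t\bar l}\overline{v^l}\rangle$.
Applying $\partial_{\bar t}$ to \eqref{eq:crit}, with $q$ fixed, gives
$\langle\Psi_{j\bar t}v^j+\Psi_{j\bar l}v^j\overline{v^l}\rangle=0$. Adding up,
$\partial_{\bar t}\partial_tV$ is the mean of the Levi form of $\Psi$ on $(1,v)$,
which is non-negative.

By item 1, item 4 follows from the concavity of $s\mapsto V(\Psi+s\Phi)$. At a given
$s$, take $\partial_su=v=\{q,u\}$ with $q$ purely imaginary, and rename $\Psi+s\Phi$
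as $\Psi$. Then $\partial_s^2V=2\Re\langle\Phi_jv^j\rangle$. Let
$Z=\langle\Psi_{jl}v^jv^l+\Psi_j\{q,v^j\}\rangle$. Differentiating \eqref{eq:crit}
gives $\langle\Phi_jv^j\rangle+\langle H(v)\rangle+Z=0$. Since
$\{q,\overline u\}=-\overline v$, the identity $\langle\{q,\Psi_jv^j\}\rangle=0$ reads
$Z=\langle H(v)\rangle$. Hence $\partial_s^2V=-4\langle H(v)\rangle\leq0$.
\end{proof}

\section{Avoiding the energy curve}\label{sec:curve}

In this section we turn the critical values $V$ into lower bounds for
determinants. We work under the following hypothesis.

\begin{hyp}\label{hyp}~
\begin{enumerate}
\item $E_0=1$, the functions $E_1,\dots,E_n$ are non-zero multiples of exponentials
$e_m$, and $K=(\sum|E_j|^2)^{1/2}$.
\item $f$ is a trigonometric polynomial, $Q\geq1$, and on $X$
\[
|\dd\log K|\leq Q,\qquad|f|+|f'|+|f''|\leq QK,\qquad|f|+|f'|\geq K/Q.
\]
\item The curve $\Gamma=\{f=0\}$ is non-empty, and $\int_\gamma\vartheta\neq0$ for
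every non-zero $\gamma\in H_1(\Gamma,\Z)$.
\end{enumerate}
\end{hyp}

The form $\vartheta$ is closed on $\Gamma$, and its periods are the imaginary parts
of the actions. Item 3 thus says that no cycle can satisfy a Bohr-Sommerfeld
condition at leading order.

Fix a smooth function $\chi$ on $\R$ with $\chi(s)=s$ for $s\geq0$, $\chi''(s)>0$ for
$s<0$, and $\chi(s)=c_0+c_1e^{2s}$ for $s\leq-1$. Let
$\chi_\tau(s)=\log\tau+\chi(s-\log\tau)$ and
\begin{equation}\label{eq:Psi}
\rho=|f|/K,\qquad\Psi_\tau[f]=\log K+\chi_\tau(\log\rho).
\end{equation}
This function is smooth, and it is a convex non-decreasing function of $\log|f|$ and
$\log K$. It is at least $\max(\log|f|,\log(\tau K)+c_0)$, and equals $\log|f|$ where
$\rho\geq\tau$.

\begin{prop}\label{prop:displace}
There are absolute constants $c,C>0$ with the following property. Assume Hypothesis
\ref{hyp}, let $0<\delta\leq cQ^{-3}$, and let $A$ be a real number with
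\[
A<\inf_{\varepsilon>0}V(\Psi_\delta[f]+\varepsilon|y|^2)-CQ^3\delta.
\]
Then there exist arbitrarily small $\xi\in\C^{n+1}$ for which
$\widetilde f=f+\sum\xi_jE_j$ has no zero on some admissible torus $\Lambda$ with
$\av{\log|\widetilde f|}\Lambda\geq A$.
\end{prop}

In the rest of this section, $\Lambda$ is the special torus of
$\Psi_\tau[f]+\varepsilon|y|^2$, with $0<\varepsilon\leq1$. Let
\[
\nu=\frac{\dd f-2f\partial\log K}K,\qquad a=1-\chi_\tau'(\log\rho),\qquad
b=\frac{\chi_\tau''(\log\rho)}{4\rho^2}.
\]
The functions $a$ and $\tau^2b$ are smooth functions of $\rho^2/\tau^2$, positive for
$\rho<\tau$ and zero otherwise. The Levi form is
\begin{equation}\label{eq:levi}
H=b|\nu|^2+H',\qquad H'=a\,{\rm Levi}(\log K)+\tfrac\varepsilon2\,{\rm Id}.
\end{equation}
In particular, $g$ is the flat metric where $\rho\geq\tau$.

\subsection{Area near the curve}

Let $d$ be the flat distance to $\Gamma$. By Taylor's formula and item 2, one has
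$\dist(z'-z,T_z\Gamma)\leq CQ^2|z-z'|^2$ for $z,z'$ in the lift of $\Gamma$ to $\C^2$.
By \cite[Theorems 4.18 and 4.8]{Fed}, with $r=cQ^{-2}$, the nearest point projection
$p:\{d<r\}\to\Gamma$ is well defined and $\|\dd p\|\leq(1-d/r)^{-1}$. By Newton's
method, $d\leq4Q\rho$ where $\rho\leq cQ^{-3}$. Since $\sigma$ vanishes on $\Gamma$,
the linear homotopy from $p$ to the identity gives a $1$-form $\beta$ on $\{d<r\}$
with
\begin{equation}\label{eq:beta}
\dd\beta=\sigma,\qquad|\beta|\leq\frac d{1-d/r},\qquad
\int_\gamma\vartheta-\int_{p\circ\gamma}\vartheta=\Im\int_\gamma\beta
\quad\text{for every loop }\gamma.
\end{equation}
The next lemma adapts Duval's proof \cite{Duv} of the reverse isoperimetric
inequality of \cite{GS}. Its constants are absolute.

\begin{lem}\label{lem:area}
Let $\tau\leq cQ^{-3}$. For $s\geq\tau$, the area of $\Lambda\cap\{\rho\leq s\}$ is at
most $CQ^3s$. Moreover, $d|_\Lambda$ has a regular value $s_1\in(5Q\tau,10Q\tau)$ such
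that $\Lambda_{\rm in}:=\Lambda\cap\{d\leq s_1\}$ has area at most $CQ^3\tau$ and
boundary of length at most $CQ^2$.
\end{lem}

\begin{proof}
Let $\mathcal A(s)$ be the area of $\Lambda\cap\{d<s\}$ and $l(s)$ the length of its
boundary. The metric $g$ is flat on $\{d\geq5Q\tau\}$. For almost every
$s\in(5Q\tau,r)$, Stokes' theorem and the coarea formula give
\[
\mathcal A(s)\leq\frac{s\,l(s)}{1-s/r},\qquad l(s)\leq\mathcal A'(s).
\]
Hence $e^{s/r}\mathcal A(s)/s$ is non-decreasing, and $\mathcal A(s)\leq4\pi^2es/r$.
This gives the bounds on areas. We find $s_1$ by integrating $l\leq\mathcal A'$ over
$(5Q\tau,10Q\tau)$.
\end{proof}

From now on, constants may depend on $f$ and $K$, but not on $\tau$ or $\varepsilon$.
Statements for ``$\tau$ small'' hold uniformly for $\varepsilon$ in compact subsets
of $(0,1]$. By \eqref{eq:levi}, the eigenvalues of $H$ lie in
$[\varepsilon/2,C\tau^{-2}]$, so $g$ is at least $c\tau\sqrt\varepsilon$ times the flat
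metric. By Lemma \ref{lem:area},
\begin{equation}\label{eq:flat}
\text{the area of $\Lambda$ for the flat metric is at most }C\varepsilon^{-1/2}.
\end{equation}

\subsection{Topology near the curve}

\begin{lem}\label{lem:top}
For $\tau$ small, the restriction of $p$ to each component of $\Lambda_{\rm in}$ lifts
to the universal cover of $\Gamma$.
\end{lem}

\begin{proof}
The algebraic curve $\Gamma$ has finitely many ends, which are punctured discs. A loop
in $\Gamma$ of length at most $l$ lies either in a compact set depending on $l$, or in
one end. Its homology class thus lies in a finite set, or is a multiple of the class
of an end. By item 3 of Hypothesis \ref{hyp}, there is $\omega(l)>0$ such that
\begin{equation}\label{eq:gap}
{\rm length}(\gamma)\leq l\ \text{ and }\ \Bigl|\int_\gamma\vartheta\Bigr|<\omega(l)
\quad\Longrightarrow\quad[\gamma]=0\text{ in }H_1(\Gamma,\Z).
\end{equation}

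Let $\gamma$ be a boundary circle of $\Lambda_{\rm in}$. It has bounded length and
$\int_\gamma\vartheta=0$. By \eqref{eq:beta} and \eqref{eq:gap}, it is null-homologous
in $\{d<r\}$, hence in $X$, hence in $\Lambda$. So it cuts $\Lambda$ into a disc and a
one-holed torus. The periods of $\sigma$ lie in $4\pi^2\Z$, so the area of the disc is
$\pm\int_\gamma\beta$ modulo $4\pi^2$. Consequently one of the two pieces, say
$D_\gamma$, has area at most $C\tau\,{\rm length}(\gamma)$. Applying Lemma
\ref{lem:mono} in the region where $g$ is flat, we get
$D_\gamma\subset\{d\leq C\sqrt\tau\}$.

We claim that $D_\gamma$ is the disc. By \eqref{eq:flat} and Loewner's inequality
\cite{Pu}, which bounds the squared systole of a Riemannian torus by $2/\sqrt3$ times
its area, $\Lambda$ contains a homologically non-trivial loop of flat length at most
$C\varepsilon^{-1/4}$. We may take it transverse to $\gamma$. If the complement of
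$D_\gamma$ is the disc, we close the arcs of this loop in $D_\gamma$ along $\gamma$. One
of the resulting loops is non-trivial in $H_1(\Lambda)=H_1(X)$. It lies in $D_\gamma$
and has length $O(\varepsilon^{-1/4})$. By \eqref{eq:beta}, the integral of $\vartheta$
over its projection is $O(\varepsilon^{-1/4}\sqrt\tau)$. For $\tau$ small this
contradicts \eqref{eq:gap}.

Finally, let $\Sigma$ be a component of $\Lambda_{\rm in}$. If it lay in no $D_\gamma$
with $\gamma\subset\partial\Sigma$, then $\Lambda$ would be the union of $\Sigma$ and
of these discs, and would have area $O(\tau)$. So $\Sigma$ lies in a disc on which $p$
is defined.
\end{proof}

\subsection{A virial identity}

\begin{lem}\label{lem:virial}
Let $\eta>0$. There exists $\varepsilon_0>0$ such that, for
$\varepsilon\leq\varepsilon_0$ and $\tau$ small, one has $\kappa\leq\eta/\tau$ on
$\Lambda\cap\{\rho\leq\tau/2\}$.
\end{lem}

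\begin{proof}
Let $z_0\in\Lambda$ with $\rho(z_0)\leq\tau/2$, and let $\Sigma$ be its component in
$\Lambda_{\rm in}$. From $\partial\Psi_\tau[f]=(\dd f-aK\nu)/2f$ we obtain, off
$\Gamma$ and then everywhere by continuity,
\[
2f\,\dd\partial\Psi_\tau[f]=-\dd(aK\nu)+2aK\,\partial\log K\wedge\nu.
\]
On $\Lambda$ one has $\dd\partial\Psi_\tau[f]=-\varepsilon\,\dd\partial|y|^2$, and $a$
vanishes near $\partial\Sigma$. Hence, for every smooth $v:\Sigma\to\C$,
\begin{equation}\label{eq:virial}
\int_\Sigma aK(\dd v+2v\,\partial\log K)\wedge\nu
=-2\varepsilon\int_\Sigma fv\,\dd\partial|y|^2.
\end{equation}

\emph{Choice of $v$.} Let $\dd t$ be the holomorphic $1$-form on $\Gamma$ defined by
$\sigma=\dd t\wedge\dd f$. The metric $K^2|\dd t|^2$ is uniformly equivalent to the
induced metric, hence complete. Its curvature is bounded, and non-positive since
$\log K$ is plurisubharmonic. Let $\widetilde p$ be a lift given by Lemma
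\ref{lem:top}. On the universal cover, let $Y$ be the gradient of
$(1+\dist(\cdot,\widetilde p(z_0))^2)^{1/2}$, and let $v=\dd t(Y)$. Then $K|v|\leq1$,
and the covariant derivative of $Y$ is
\[
\dd v+2v\,\partial\log K=h_1\dd t+h_2\dd\bar t,
\]
where $h_1\pm|h_2|$ are the eigenvalues of the Hessian. By Hessian comparison they are
non-negative and bounded, and they are at least $c>0$ on the unit ball $U$ centred at
$\widetilde p(z_0)$. We pull back $v,h_1,h_2$ by $\widetilde p$. Since $|fv|\leq C\tau$
on $\Sigma$, the right-hand side of \eqref{eq:virial} is $O(\tau\sqrt\varepsilon)$ by
\eqref{eq:flat}.

\emph{The left-hand side.} At $z\in\Sigma$, let $\alpha$ be the $(1,0)$-form obtained
by composing $K\dd t$, taken at $p(z)$, with the orthogonal projection onto
$T_{p(z)}\Gamma$. Since $d=O(\tau)$, one has, in the flat norm,
\[
\alpha\wedge\nu=(1+O(\tau))\sigma,\qquad
K(\dd v+2v\,\partial\log K)\equiv h_1\alpha+h_2\overline\alpha+O(\tau)\pmod\nu.
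\]
Let $\theta$ be a $(1,0)$-form. A $g$-orthonormal basis of $T\Lambda$ is a $g$-unitary
basis of $\C^2$, so on $\Lambda$ both $|\theta\wedge\nu|$ and
$|\overline\theta\wedge\nu|$ are at most $|\theta|_g|\nu|_g\,\sigma$. With
$\theta^\perp=(-\theta_2,\theta_1)$, one has $|\theta|_g^2=H(\theta^\perp)/\kappa$. Gram's
identity and \eqref{eq:levi} give
\[
|\theta|_g^2|\nu|_g^2=\Bigl|\frac{\theta\wedge\nu}\sigma\Bigr|^2
+\frac{|H'(\theta^\perp,\nu^\perp)|^2}{\det H}
\leq\Bigl|\frac{\theta\wedge\nu}\sigma\Bigr|^2+\frac{C|\theta|^2}{b+\varepsilon}.
\]
Here we used the Cauchy--Schwarz inequality for $H'$, and
\[
\det H=bH'(\nu^\perp)+\det H'\geq c(b+\varepsilon)H'(\nu^\perp).
\]
The real part of the integrand on the left of \eqref{eq:virial} is therefore at least
\[
\Bigl(a(h_1-|h_2|)-C\frac\tau{\sqrt\varepsilon}-C\frac a{b+\varepsilon}\Bigr)\sigma.
\]
Now $a/(b+\varepsilon)\to0$ uniformly as $\tau\to0$. Indeed, for any $s\in(0,1)$, one has
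$b\geq c(s)\tau^{-2}$ where $\rho\leq(1-s)\tau$, and $a\leq Cs$ elsewhere. Since $\Sigma$
has area $O(\tau)$, we obtain for $\tau$ small
\begin{equation}\label{eq:small}
\int_{\Sigma\cap\widetilde p^{-1}(U)}a\,\sigma\leq C\tau\sqrt\varepsilon.
\end{equation}

\emph{Conclusion.} Suppose that $\tau\kappa(z_0)>\eta$. Let $\zeta$ be a unitary affine
coordinate along $\ker f'(z_0)$, centred at $z_0$, and let $w=f/(\tau K(z_0))$. These
are holomorphic coordinates on a set $\{|\zeta|<c,|w|<1\}$. There
$|\sigma(\partial_\zeta,\partial_w)|$ is comparable to $\tau$, and
\[
\frac\rho\tau=\frac{K(z_0)}K|w|,\qquad
\frac\nu\tau=\frac{K(z_0)}K(\dd w-2w\,\partial\log K).
\]
By \eqref{eq:levi}, the matrix of $H$ in these coordinates is bounded in $C^1$. Its
determinant is comparable to $\tau^2\kappa^2$. Hence, on a coordinate ball around $z_0$
of radius depending only on $\eta$, one has $a\geq c$ and $g/\tau$ is equivalent to the
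Euclidean metric, with a constant depending only on $\eta$. If the radius is small, the
component of $z_0$ in the intersection of $\Lambda$ with this ball lies in
$\Sigma\cap\widetilde p^{-1}(U)$. Its area is at least $c(\eta)\tau$ by Lemma
\ref{lem:mono}. For small $\varepsilon$ this contradicts \eqref{eq:small}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:displace}]
Let $V(\tau,\varepsilon)=V(\Psi_\tau[f]+\varepsilon|y|^2)$. By Proposition \ref{prop:V}
and Lemma \ref{lem:area}, for $\tau\leq\delta$,
\[
0\leq\partial_\tau V=\tau^{-1}\av a\Lambda\leq CQ^3,\qquad
\partial_\varepsilon V=\av{|y|^2}\Lambda\geq0,
\]
with $C$ absolute. So $V_*:=\inf_{\tau,\varepsilon}V(\tau,\varepsilon)>A$. Let $\eta>0$
be small. Choose $\varepsilon_1\leq\varepsilon_0(\eta)$ such that
$V(\tau,\varepsilon_1)\leq V_*+\eta$ for $\tau$ small. For each such $\tau$, the mean
value theorem gives $\varepsilon\in(\varepsilon_1/2,\varepsilon_1)$ with
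$\varepsilon\av{|y|^2}\Lambda\leq2\eta$. With this choice,
\begin{equation}\label{eq:value}
\av{\Psi_\tau[f]}\Lambda\geq V_*-2\eta.
\end{equation}

Let $\widetilde f=f+\tau\sum\xi_jE_j$, with $\xi_j$ independent and uniform in the disc
of radius $1/(2n+2)$. Its zeros lie in $\{\rho\leq\tau/2\}$. Let $R_j$ be the part of
this set where $|E_j|=\max_i|E_i|$. On $R_j$, the equation $\widetilde f=0$ reads
$\phi=-\xi_j$, where
\[
\phi=\frac f{\tau E_j}+\sum_{i\neq j}\xi_i\frac{E_i}{E_j}.
\]
On $R_j$, the form ${\rm Levi}(\log K)$ is comparable to $\sum_i|\dd(E_i/E_j)|^2$, and
\[
\dd\frac f{\tau E_j}=\frac K{E_j}\,\frac\nu\tau
+\frac f{\tau E_j}\,\partial\log\sum_i\Bigl|\frac{E_i}{E_j}\Bigr|^2.
\]
By \eqref{eq:levi}, $|\dd\phi|^2\leq CH$ as Hermitian forms, that is,
$|\dd\phi|_g^2\leq C\kappa$. By Lemmas \ref{lem:area} and \ref{lem:virial}, the Lebesgue
measure of $\phi(\Lambda\cap R_j)$ is at most
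$C\int_{\Lambda\cap R_j}\kappa\sigma\leq C\eta$. As $\phi$ does not involve $\xi_j$, the
probability that $\widetilde f$ vanishes somewhere on $\Lambda$ is at most $C\eta$.

At each point, integrating over the coefficient of the largest $E_j$ gives
\[
\E\,(\Psi_\tau[f]-\log|\widetilde f|)^+\leq C\min(1,\tau/\rho).
\]
The mean over $\Lambda$ of the right-hand side is $O(\sqrt\tau)$, by Lemma
\ref{lem:area} with $s=\sqrt\tau$. We conclude by Markov's inequality and
\eqref{eq:value}, taking $\eta$ and then $\tau$ small.
\end{proof}

\section{Global results}\label{sec:global}

\subsection{Sharpness of the upper bound}

We first check that the last item of Hypothesis \ref{hyp} is generic.

\begin{lem}\label{lem:generic}
Let $f$ be a trigonometric polynomial whose Newton polygon $\mathcal N$ has non-empty
interior. Suppose that $f'\neq0$ on $\{f=0\}$, and that the one-variable polynomials
carried by the edges of $\mathcal N$ have simple roots. Then almost every nearby
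polynomial with frequencies in $\mathcal N$ satisfies item 3 of Hypothesis \ref{hyp}.
\end{lem}

\begin{proof}
The closure $\overline\Gamma$ of $\Gamma$ in the toric surface of $\mathcal N$ is smooth
and transverse to the boundary divisor \cite{Kho}, so nearby curves form a trivial
fibration. By adjunction, and since $H^1(\Hol)=0$ on a toric surface, the forms
$h\,\dd t$, where $h$ has frequencies in $\mathcal N$, are all the differentials on
$\overline\Gamma$ which are holomorphic on $\Gamma$ with at most simple poles. Together
with their conjugates, they span $H^1(\Gamma,\C)$.

For $\gamma\in H_1(\Gamma,\Z)$, the period $\int_\gamma\vartheta$ is a real-analytic
function of $f$, whose derivative in the direction $h$ is $\pm\Im\int_\gamma h\,\dd t$. If
$\gamma\neq0$ it is non-constant, so it vanishes on a null set. There are countably many
$\gamma$.
\end{proof}

Let $I_\Omega^{\rm sp}(f)\geq I_\Omega(f)$ be the infimum in \eqref{eq:I} restricted to
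the tori $\Lambda_\Psi\subset\Omega$, with $\Psi\in\mathcal P$.

\begin{prop}\label{prop:lower}
Let $f\in\Hol(\Omega)$ and let $A<I_\Omega^{\rm sp}(f)$ be real. Every neighbourhood of
$f$ in $\Hol(\Omega)$ contains a trigonometric polynomial $\widetilde f$ such that
$\lim_kF_k(\widetilde f)$ exists and is at least $A$.
\end{prop}

\begin{proof}
\emph{Step 1: the perturbation.} Any compact subset of $B$ lies in the interior of a
compact polygon $P=\{\ell\leq1\}\subset B$, where $\ell=\max_{1\leq j\leq n}\ell_j$,
$\ell_j(y)=-m_j\cdot y$, $m_j\in\mathbb Q^2$, and each $\ell_j$ defines a side. Let
$\eta>0$ be small, with $(1+4\eta)P\subset B$. Let $N\to+\infty$ along the integers such
that all $Nm_j\in\Z^2$. Constants are independent of $N$ in this proof. We set $E_0=1$,
$\ell_0=1$, and
\[
E_j=e^{-N}e_{Nm_j}\quad(1\leq j\leq n),\qquad\text{so that }
|E_j|=e^{N(\ell_j-1)}\quad(0\leq j\leq n).
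\]
This defines $K$. For $t=(t_0,t',t'',t_1,\dots,t_n)$, let
\[
f_t=f_t^{\rm low}+\sum_{j=1}^nt_jE_j,\qquad
f_t^{\rm low}=\sum_{|m|\leq\sqrt N}\widehat f(m)e_m+t_0+t'e^{iz_1}+t''e^{iz_2}.
\]
We draw $t_0,t',t''$ uniformly in the disc of radius $\eta$, and $t_1,\dots,t_n$ uniformly
on the unit circle, independently. If $P$ is large, $\eta$ small and $N$ large, then
$f_t$ lies in the interior of the given neighbourhood of $f$.

The function $f_t^{\rm low}$ and its first two derivatives are bounded on
$\{\ell\leq1+4\eta\}$. They are $O(K)$ on $X$. Indeed, if $\ell(y)=s\geq1$ and
$|m|\leq\sqrt N$, then
\[
|e_m(z)|\leq e^{-m\cdot y/s}e^{C\sqrt N(s-1)}\leq e^{-m\cdot y/s}K,
\]
and $y/s\in P$.

\emph{Step 2: transversality.} We claim that item 2 of Hypothesis \ref{hyp} holds for
$f_t$, with $Q=N^6/2$, with probability $1-O(N^{-2})$. Only the lower bound needs a proof.
Where $\ell\geq1$, all the $E_j$ with $j\geq1$, except at most two adjacent ones, are
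$O(e^{-cN}K)$. Adjacent $m_j$ are linearly independent, so $|f_t'|\geq cNK$ there. On
$\{\ell\leq1\}$, $K$ is bounded and the jet $(f_t,f_t')\in\C^3$ is $CN^2$-Lipschitz.
Thanks to $(t_0,t',t'')$, its law at each point has bounded density. At a given point it
is thus smaller than $CN^{-5}$ with probability $O(N^{-30})$. A union bound over a net of
mesh $N^{-7}$, which has $O(N^{28})$ points, proves the claim.

\emph{Step 3: an auxiliary barrier.} Let $\delta=N^{-19}$. Let $\widetilde\ell$ be a
mollification of $\ell$ with $|\widetilde\ell-\ell|\leq\eta/4$, and let
\[
\Theta=\log K+N(\widetilde\ell-1-3\eta),\qquad
V^\sharp(t)=\inf_{\varepsilon>0}V\bigl(\rmax(\Psi_\delta[f_t],\Theta)+\varepsilon|y|^2\bigr).
\]
One has $-C\log N\leq\Psi_\delta[f_t]-\log K\leq C$. Hence the regularised maximum equals
$\Psi_\delta[f_t]$ on $\{\ell\leq1+2\eta\}$, and it equals $\Theta$, a function of $y$, near
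$\{\ell\geq1+4\eta\}$. By Lemma \ref{lem:confine}, the corresponding tori lie in
$\{\ell<1+4\eta\}\subset\Omega$. On this set, at $t=0$, one has
$|f_t-f|\leq Ce^{-c\sqrt N}=o(\delta)$, so that $\Psi_\delta[f_t]\geq\log|f|-o(1)$. By item
3 of Proposition \ref{prop:V} and monotone convergence,
\[
\E\,V^\sharp(t)\geq V^\sharp(0)\geq I_\Omega^{\rm sp}(f)-o(1).
\]
By items 1 and 2 of the same proposition, $V^\sharp\leq C$. We can therefore fix $t$ such
that the conclusion of Step 2 holds and
\begin{equation}\label{eq:sharp}
V^\sharp(t)\geq I_\Omega^{\rm sp}(f)-o(1).
\end{equation}

\emph{Step 4: removing the barrier.} We construct a smooth plurisubharmonic function
$\Psi'$, with bounded Levi form, such that $\sup|\Psi'-\Psi_\delta[f_t]|=o(1)$ and such that
$\dd\dd^c\Psi'$ vanishes on $M+iy$ whenever $\ell(y)=1+2\eta$.

Choose $s\in(0,\eta/2)$ such that at each point of $\{\ell=1+2\eta\}$, at most two of the
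$\ell_j$ exceed $\ell-3s$. Let $\psi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,s]$
and to $0$ on $[2s,+\infty)$. For $0\leq j\leq n$, let
$\psi_j=\prod_{i\neq j}\psi(\ell_i-\ell_j)$. Define $\Psi^{\rm cut}$ by \eqref{eq:Psi}, with
$\tau=\delta$, replacing $f$ and $K^2$ by
\[
\psi_0f_t^{\rm low}+\sum_{j\geq1}\psi_jt_jE_j\qquad\text{and}\qquad
\sum_{j\geq0}\psi_j^2|E_j|^2.
\]
Where $\psi_j\neq1$ one has $|E_j|\leq e^{-sN}K$. Hence
$\Psi^{\rm cut}-\Psi_\delta[f_t]=O(e^{-sN/2})$ in $C^2(\{\ell\leq1+4\eta\})$. Near a torus
$M+iy$ with $\ell(y)=1+2\eta$, at most two indices $i,j\geq1$ contribute, and
$\ell_i-\ell_j=N^{-1}\log|E_i/E_j|$. So $\Psi^{\rm cut}-\log|E_j|$ is a function of
$E_i/E_j$ there. This quotient maps the torus into a circle; therefore
$\dd\dd^c\Psi^{\rm cut}$ vanishes on the torus.

Let $\varphi(y)$ be smooth, supported in $\{\ell<1+4\eta\}$, and equal to $1$ near
$\{\ell=1+2\eta\}$. Let $\Phi(y)$ be the convolution of $(\ell-1)^+$ with a fixed Gaussian.
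Its Hessian is bounded and positive definite, and $N\Phi-\log K=O(N)$ uniformly. Then
\[
\Psi'=(1-N^{-2})\bigl((1-\varphi)\Psi_\delta[f_t]+\varphi\Psi^{\rm cut}\bigr)+N^{-1}\Phi
\]
has the required properties, since the last term absorbs the exponentially small error in
the Levi form on the support of $\varphi$.

By Lemma \ref{lem:confine}, the special torus of $\Psi'+\varepsilon|y|^2$ lies in
$\{\ell<1+2\eta\}$, where $\rmax(\Psi',\Theta)=\Psi'$. By uniqueness,
\[
V(\Psi'+\varepsilon|y|^2)=V\bigl(\rmax(\Psi',\Theta)+\varepsilon|y|^2\bigr).
\]
With item 1 of Proposition \ref{prop:V} and \eqref{eq:sharp}, this yields
\begin{equation}\label{eq:final}
\inf_{\varepsilon>0}V(\Psi_\delta[f_t]+\varepsilon|y|^2)\geq I_\Omega^{\rm sp}(f)-o(1).
\end{equation}

\emph{Step 5: conclusion.} The Newton polygon $\mathcal N$ of $f_t$ has vertices $Nm_j$,
and its edges carry binomials. Moreover $|e_m|\leq e^NK$ for $m\in\mathcal N$. By Lemma
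\ref{lem:generic}, an arbitrarily small perturbation of $f_t$ with frequencies in
$\mathcal N$ satisfies Hypothesis \ref{hyp} with $Q=N^6$, as well as \eqref{eq:final}.
Since $Q^3\delta=N^{-1}$, Proposition \ref{prop:displace} provides $\widetilde f$ for large
$N$. We conclude by Proposition \ref{prop:upper}, applied in the tube $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Proposition \ref{prop:lower} and a diagonal argument, there are trigonometric
polynomials $f_k\to f$ with $\liminf F_k(f_k)\geq I_\Omega^{\rm sp}(f)$. Together with
the first item, this proves the second one, and also that
\begin{equation}\label{eq:sp}
I_\Omega^{\rm sp}(f)=I_\Omega(f).
\end{equation}
The two items show that $I_\Omega(f)$ is the decreasing limit of
$\limsup_k\sup_{h\in\mathcal U}F_k(f+h)$, as $\mathcal U$ runs through a countable basis of
neighbourhoods of $0$. By Fatou's lemma, $I_\Omega(f-\lambda)$ inherits the sub-mean value
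inequality from $F_k$. It is upper semicontinuous by \eqref{eq:I}. For $\lambda\notin f(M)$
it equals $\av{\log|f-\lambda|}M$, by Proposition \ref{prop:upper}. The last assertions
follow.
\end{proof}

\subsection{Random symbols}

We now work in the setting of Theorem \ref{thm:2}, and write $G=\sum s_m\xi_me_m$. Let
\[
\|h\|_s=\sum|\widehat h(m)|e^{sh_B(m)},\qquad
\|h\|_{\mathcal H}^2=\sum|\widehat h(m)|^2/s_m^2.
\]
The norms $\|\cdot\|_s$ with $s<1$ define the topology of $\Hol(\Omega)$, and
$\E\|G\|_s<\infty$ for $s<1$. For $s<1<s'$ one has
$c\|h\|_s\leq\|h\|_{\mathcal H}\leq C\|h\|_{s'}$. The function $F_k$ is
plurisubharmonic, and for $\delta>0$ and $h\in\Hol(\Omega)$,
\begin{equation}\label{eq:apriori}
F_k(h)\leq\log\|h\|_0,\qquad\E F_k(h+\delta G)\geq\E\log|\delta s_0\xi_0|.
\end{equation}
The second bound is obtained by averaging first over the constant term of $G$.

\begin{lem}\label{lem:gauss}
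For every $f\in\Hol(\Omega)$ and $\delta>0$, one has
$\liminf\E F_k(f+\delta G)\geq I_\Omega(f)$.
\end{lem}

\begin{proof}
We may assume that $I=I_\Omega(f)$ is finite. Let $\eta>0$. Choose an admissible
$\Lambda\subset\Omega$ with $\av{\log|f|}\Lambda<I+\eta$, and $\theta\in(0,1/3)$ with
$\Lambda\subset M+i(1-3\theta)B$. By Proposition \ref{prop:upper} in this smaller tube,
there is $r_0>0$ such that, for large $k$,
\begin{equation}\label{eq:ball}
F_k(f+h)\leq I+\eta\qquad\text{whenever }\|h\|_{1-3\theta}\leq r_0.
\end{equation}
By Theorem \ref{thm:1}, there are $h_k\to0$ in $\Hol(\Omega)$ with $F_k(f+h_k)\to I$.

We first replace $h_k$ by a perturbation which is small in $\mathcal H$. For
$|\Re w|\leq2\theta$, let
\[
h_{k,w}=\sum e^{-wh_B(m)}\widehat{h_k}(m)e_m,\qquad\text{so that }
\|h_{k,w}\|_{1-\theta+\Re w}=\|h_k\|_{1-\theta}\to0.
\]
For large $k$, the subharmonic function $w\mapsto F_k(f+h_{k,w})$ is at most $I+\eta$ on
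this strip, and exceeds $I-\eta$ at $0$. By the three lines theorem it exceeds $I-3\eta$ at
some $w$ with $\Re w=2\theta$. Write $h_{k,w}=\zeta_kv_k$ with $\|v_k\|_{\mathcal H}=1$;
then $\zeta_k\to0$.

Fix $r\in(0,\delta)$ small. By \eqref{eq:ball}, the subharmonic function
$\psi(\zeta)=F_k(f+\zeta v_k)-I-\eta$ is non-positive for $|\zeta|\leq2r$, and
$\psi(\zeta_k)\geq-4\eta$. Let $\psi^*(s)$ be its mean on the circle of radius $s$. By
Poisson's formula, $\psi^*(r)\geq-12\eta$ for large $k$. Since $\psi^*$ is non-decreasing
and convex in $\log s$, and $\psi^*(2r)\leq0$, we get
\[
\psi^*(s)\geq-12\eta\bigl(1+\log_2^+(r/s)\bigr)\qquad\text{for all }s>0.
\]
Finally $G=\xi v_k+G'$, where $\xi$ is a standard complex Gaussian variable and $G'$ is
independent of $\xi$, with a rotation-invariant law. By the sub-mean value inequality,
\[
\E F_k(f+\delta G)\geq\E F_k(f+\delta\xi v_k)\geq I-C\eta,
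\]
with $C$ absolute.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\phi_k(r)=\E F_k(f_0+rG)$. If $G'$ is an independent copy of $G$, then
$f_0+\sqrt{1+\delta^2}\,G$ has the law of $f+\delta G'$. By Lemma \ref{lem:gauss},
\eqref{eq:apriori} and Fatou's lemma,
\[
\liminf\phi_k\bigl(\sqrt{1+\delta^2}\bigr)\geq\E I_\Omega(f).
\]
The $\phi_k$ are convex in $\log r$ and locally uniformly bounded, hence equicontinuous at
$r=1$. Thus $\liminf\E F_k(f)\geq\E I_\Omega(f)$.

On the other hand, $\limsup F_k(f)\leq I_\Omega(f)\leq\log\|f\|_0$ almost surely. By
\eqref{eq:apriori} and Fatou's lemma, $I_\Omega(f)$ is integrable. By dominated
convergence, $\E(F_k(f)-I_\Omega(f))^+\to0$. Therefore $\E|F_k(f)-I_\Omega(f)|\to0$.

The same holds with $f_0-\lambda$ in place of $f_0$, and these expectations are bounded
locally uniformly in $\lambda$. Hence $F_k(f-\cdot)\to I_\Omega(f-\cdot)$ in
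$L^1_{\rm loc}(\C)$, in probability. It remains to take Laplacians.
\end{proof}

\section{An example with two-dimensional spectrum}\label{sec:example}

We now prove Theorem \ref{thm:3} by exhibiting the optimal torus. Let $x^+$ and $x^-$ be
the zeros of $f_0-\lambda_0$. Their Jacobians have opposite signs, and we label them so
that the one at $x^+$ is positive. Lift them so that $v=x^--x^+$ satisfies $0<|v_j|<\pi$,
and set
\[
\epsilon_1=-\operatorname{sign}v_2,\qquad\epsilon_2=\operatorname{sign}v_1.
\]
Let $U=U_1\times U_2$ be an open rectangle containing both points, with sides shorter than
$\pi$. Choose $\gamma(x)=(\gamma_1(x_2),\gamma_2(x_1))$ smooth and periodic, with zero
mean, such that $|\gamma_j|\leq1$ and $\gamma=\epsilon$ on $U$. Let
\[
\Lambda(r)=\{x+ir\gamma(x);\ x\in M\},\qquad\Omega_r=M+i(-r,r)^2.
\]
On $\Lambda(r)$, the form $\vartheta$ is exact and
$\sigma=(1+r^2\gamma_1'\gamma_2')\dd x_1\wedge\dd x_2$. If $c$ and $\mathcal E$ are small,
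then for $0<r\leq R$ and $\lambda\in\mathcal E$ the following holds. The torus
$\Lambda(r)$ is admissible, and $|y-r\gamma(x)|^2$ is strictly plurisubharmonic on
$\overline{\Omega_R}$. Moreover, $f-\lambda$ has exactly two zeros on $\Lambda(r)$; they are
non-degenerate, and lie over points close to $x^\pm$.

\begin{prop}\label{prop:example}
For $0<r<R$ and $\lambda\in\mathcal E$, one has
$I_{\Omega_r}(f-\lambda)\geq\av{\log|f-\lambda|}{\Lambda(r)}$.
\end{prop}

\begin{proof}
For $\tau$ small, the restriction to $\Lambda(r)$ of $\dd\dd^c\chi_\tau(\log|f-\lambda|)$ is
$2\pi(n^+-n^-)\dd x_1\wedge\dd x_2$, where $n^\pm$ are smooth probability densities supported
near $x^\pm$. Let $X^\pm$ be independent random points with these densities, and let
\[
Z=2\pi\int_0^1\E\bigl[(X^--X^+)\,\delta_{(1-t)X^++tX^-}\bigr]\dd t.
\]
This vector field is smooth, compactly supported in $U$, and
${\rm div}\,Z=2\pi(n^+-n^-)$. Its components have the signs of those of $v$. We can thus
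write $Z=(\epsilon_2\phi_2,-\epsilon_1\phi_1)$ with $\phi_j\geq0$. For $0<s<R-r$, let
\[
\Psi=\chi_\tau(\log|f-\lambda|)+s\sum_{j=1}^2\phi_j(x)e^{(\epsilon_jy_j-r)/s}
+C_\tau s|y-r\gamma(x)|^2.
\]
Since $\phi_j\geq0$ is smooth, $|\dd\phi_j|^2\leq C\phi_j$. Completing the square, the Levi
form of the middle term is at least $-C(\tau)s$ on $\overline{\Omega_{r+s}}$. So $\Psi$ is
strictly plurisubharmonic there if $C_\tau$ is large, independently of $s$.

On $\Lambda(r)$, the form $\dd^c$ of the last term vanishes. That of the middle term is
$-\sum\epsilon_j\phi_j\dd x_j$, whose differential is $-{\rm div}\,Z\,\dd x_1\wedge\dd x_2$.
Hence $\dd\dd^c\Psi$ vanishes on $\Lambda(r)$.

Taking the regularised maximum with a steep convex function of $y$, we extend $\Psi$ from a
neighbourhood of $\overline{\Omega_r}$ to an element of $\mathcal P$. By uniqueness,
$\Lambda_\Psi=\Lambda(r)$. By item 4 of Proposition \ref{prop:V}, every
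$\Lambda_{\Psi'}\subset\Omega_r$ satisfies
\[
\av{\chi_\tau(\log|f-\lambda|)}{\Lambda_{\Psi'}}+C'(\tau)s\geq\av\Psi{\Lambda_{\Psi'}}
\geq V(\Psi)\geq\av{\log|f-\lambda|}{\Lambda(r)}.
\]
We let $s\to0$, then $\tau\to0$, and we use \eqref{eq:sp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
For $r<R$ one has $\Lambda(r)\subset\Omega_R$. Hence, for $\lambda\in\mathcal E$,
\[
I_{\Omega_R}(f-\lambda)\leq\av{\log|f-\lambda|}{\Lambda(r)}\leq I_{\Omega_r}(f-\lambda).
\]
Since admissible tori are compact, the right-hand side decreases to the left-hand side as
$r\uparrow R$, pointwise and thus in $L^1_{\rm loc}$. Taking Laplacians,
$\mu_{\Omega_R}(f)$ coincides on $\mathcal E$ with the image under $f$ of the normalised area
of $\Lambda(R)$. The preimages of $\mathcal E$ in $\Lambda(R)$ and in $M+iR\epsilon$ both lie
over $U$, where these two tori coincide. There $f$ is a $C^1$ two-sheeted covering of
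$\mathcal E$, which gives the claim.
\end{proof}

\end{document}
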